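\documentclass[preprint,11pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\E}{\mathrm{E}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fr}{\mathrm{free}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\sd}{sd}

\begin{document}

\begin{frontmatter}

\title{Surface-Order Variance of Spin Glass Interface Free Energies
under Arbitrary Boundary Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in the Edwards--Anderson model with Gaussian couplings the
difference between the free energies under any two coupling-independent
boundary conditions has variance at most of the order of the surface area.
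This holds in every dimension and at every temperature, including zero.
The bound, which goes back to a conjecture of Fisher and Huse, was known for
boundary conditions that are related by a gauge transformation. We obtain it
with an explicit constant and with exponential tails, and show that its order
is exact when free boundary conditions are compared with fixed or periodic ones.
It is applied to Gibbs states drawn from metastates, to self-averaging of the
surface free energy, and to the influence of the boundary on local energies.
\end{abstract}

\end{frontmatter}

\section{Introduction}
Let $\Lambda_L=\{1,\ldots,L\}^d$, and let $(J_{xy})$ be independent standard normal
variables indexed by the edges of $\ZZ^d$. For a set $\Xi$ of configurations of
the spins that surround $\Lambda_L$ and a nonrandom function $h:\Xi\to\RR$, consider
the free energy of the Edwards--Anderson model \cite{EA},
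\begin{equation}
F^h=-\frac1\beta\log\sum_{\xi\in\Xi}\sum_{\sigma}
\exp\beta\Bigl(\sum_{x,y\in\Lambda_L}J_{xy}\sigma_x\sigma_y
+\sum_{x\in\Lambda_L,\,y\notin\Lambda_L}J_{xy}\sigma_x\xi_y-h(\xi)\Bigr).
\label{EqF}
\end{equation}
Here $\sigma$ ranges over $\{-1,1\}^{\Lambda_L}$ and the sums in the exponent are over
edges. A fixed boundary condition corresponds to a set $\Xi$ with one element, and a
general $h$ describes an arbitrary system on the outside of the box. Deleting the
boundary edges gives the free energy $F^\fr$ with free boundary conditions. The
difference between the free energies under two boundary conditions, with the same
couplings, is called an \emph{interface free energy}.

Two bounds on its variance are immediate. The difference is at most a multiple of the
sum of the absolute boundary couplings, which gives the order $L^{2(d-1)}$. It is also
Lipschitz in every coupling, so that the Gaussian Poincar\'e inequality gives the order
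$L^d$. The Poincar\'e inequality would give more if the correlations
$\langle\sigma_x\sigma_y\rangle$ far from the boundary were known to be insensitive to the
boundary condition, but at low temperature this is one of the main unsettled
questions about the model.

In this paper we show that the variance is $O(L^{d-1})$ for every pair of boundary
conditions, however sensitive the correlations may be. The reason is that, after
averaging over the couplings, the spins in the box are uniformly distributed under
every boundary condition. Two averaged Gibbs measures thus differ only at the
boundary, and we show that the distance between the averaged measures controls the
fluctuations of the free energy difference. The proof conditions on a configuration
sampled from the Gibbs measure. Given this configuration the couplings have a
uniformly log-concave law, and a single conditional inequality controls both the
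conditional variance and the variance of the conditional mean.

Fisher and Huse \cite{FH86,FH87} argued that interface free energies fluctuate at most on
the scale $L^{(d-1)/2}$, and made this one of the two halves of their argument against
the existence of many states. The bound has been proved for two boundary conditions
that are \emph{gauge related}, meaning that one is turned into the other by reversing
the signs of some boundary couplings. Examples are periodic and antiperiodic
conditions, or two fixed conditions. This result is due to Aizenman and Fisher,
Newman and Stein, and Contucci and Giardin\`a; see \cite{Stein,CG}. Its proof uses that
the difference has mean zero given the interior couplings, which is false for free
versus fixed or free versus periodic conditions. For the first of these pairs the
recent paper \cite{CWZ} obtains the variance bound $O(L^d\wedge L^{2(d-1)})$, and we know of no
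better one at low temperature. For Gibbs states in infinite volume, Arguin, Newman,
Stein and Wehr \cite{ANSW} proved a lower bound of order $L^d$ under a hypothesis of
incongruence, and could confront it with an upper bound for $d=2$. The relation between
the finite-volume and infinite-volume notions is discussed in \cite{NS24}.

Our method has two close relatives. The log-concavity of Gaussian disorder given a
Gibbs sample, combined with the Brascamp--Lieb inequality, has been used for spin
glasses in \cite{AL,BM,LargeD}. In optimal transport, where the use of this inequality
goes back to \cite{DM}, Ruan \cite{Ruan} and Letrouit and Manole \cite{LM} proved that the
Brenier potential for a uniformly log-concave source is a Lipschitz function of the
target, from the Wasserstein distance $W_2$ to $L_2$. Inequality (\ref{EqStability})
below is the analogue of their theorem for log-partition functions. At zero
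temperature the ground state energy is, up to sign, a Brenier potential, and their
theorem could take the place of (\ref{EqStability}).

Section~\ref{SecMain} contains the main theorem, for general systems of bonds.
Section~\ref{SecApp} gives three applications, and Section~\ref{SecBC} specializes the
theorem to the usual boundary conditions and adds a matching lower bound. The theorem
is proved in Section~\ref{SecProof}, the applications in Section~\ref{SecProofApp}, and
the results of Section~\ref{SecBC} in an appendix.

We write $|\cdot|$ for both the Euclidean norm and the cardinality of a set, $x\cdot y$ for
the inner product, and $\sd$ for the standard deviation. For probability measures $p$
and $p'$ on a Euclidean space, $W_2^2(p,p')$ is the minimum of $\E|\xi-\xi'|^2$ over all
couplings of $\xi\sim p$ and $\xi'\sim p'$.

\section{Main result}
\label{SecMain}
The geometry of the lattice plays no role in the theorem. Let $\Lambda$ be a finite set
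of sites, and let $I$ and $B\neq\emptyset$ be disjoint finite sets, whose elements are
called interior bonds and boundary bonds. Every bond $e$ is attached to a subset of
$\Lambda$. For $\sigma\in\{-1,1\}^\Lambda$ we denote by $\sigma_e$ the product of the spins in
this subset, an empty product being 1.

The couplings $(J_e: e\in I\cup B)$ are independent, with densities $e^{-V_e}$ such that
\begin{equation}
V_e\in C^2(\RR),\qquad V_e(-t)=V_e(t),\qquad V_e''\ge 1.
\label{EqCouplings}
\end{equation}
The main example is the standard normal law. Since a bond may be attached to any
number of sites, centered random fields and multi-spin interactions are included.

A \emph{boundary condition} is a nonrandom function $h:\Xi_h\to\RR$ on a finite, nonempty
set $\Xi_h\subset[-1,1]^B$. Its Hamiltonian and its free energy at inverse temperature
$\beta$ are
\begin{align*}
H^h(\sigma,\xi)&=-\sum_{e\in I}J_e\sigma_e-\sum_{e\in B}J_e\xi_e\sigma_e+h(\xi),\\
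F^h&=-\frac1\beta\log\sum_{\xi\in\Xi_h}\sum_\sigma e^{-\beta H^h(\sigma,\xi)}.
\end{align*}
The corresponding Gibbs expectation is written $\langle\cdot\rangle_h$. For $\beta=\infty$
we let $F^h$ be the minimum of $H^h$, and $\langle\cdot\rangle_h$ the uniform average over
the minimizers. The free boundary condition has $\Xi_h=\{0\}$ and $h=0$. Finally, let
$$p_h(\zeta)=\E\langle 1_{\xi=\zeta}\rangle_h,\qquad \zeta\in\Xi_h,$$
be the Gibbs law of the boundary variable, averaged over the couplings.

\begin{theorem}
\label{ThMain}
Assume (\ref{EqCouplings}). For every $0<\beta\le\infty$ and any two boundary conditions
$h$ and $h'$,
\begin{equation}
\var\bigl(F^h-F^{h'}\bigr)\le W_2^2(p_h,p_{h'})\le 4|B|.
\label{EqMain}
\end{equation}
Furthermore, the difference $\Delta=F^\fr-F^h$ satisfies $\var\Delta\le|B|$ and
\begin{equation}
\E\exp\Bigl(\frac{|\Delta-\E\Delta|}{20\sqrt{|B|+7/\beta^2}}\Bigr)\le 2.
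\label{EqTail}
\end{equation}
\end{theorem}

The variance is relative to all couplings, interior and boundary. The bounds $4|B|$
and $|B|$ do not involve the number of interior bonds or the size of $h$. The constants
in (\ref{EqMain}) cannot be lowered in this generality: equality holds if the couplings
are standard normal, $\sigma_e=1$ for $e\in B$, and $h$ and $h'$ prescribe
$\xi=(1,\ldots,1)$ and $\xi=(-1,\ldots,-1)$.

Some symmetry is needed for a result of this type. In the ordered phase of the
random field Ising ferromagnet in dimension three \cite{BK}, the difference between the
free energies with plus and minus boundary conditions has covariance bounded away
from zero with each of the fields, and hence has variance of order $L^3$. We do not
know whether the convexity in (\ref{EqCouplings}) is needed. In particular, the theorem
does not cover couplings with values $\pm1$.

\section{Applications}
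\label{SecApp}
Throughout this section the couplings are standard normal.

\subsection{Interfaces between Gibbs states}
\label{SecMeta}
Consider the nearest-neighbour model on $\ZZ^d$, with $\beta<\infty$ and $L\ge3$. Let $E_L$ be
the set of edges with both endpoints in $\Lambda_L$, and
$H_L(\sigma)=-\sum_{e\in E_L}J_e\sigma_e$. Let $\partial\Lambda_L$ be the set of sites of
$\Lambda_L$ with a neighbour outside $\Lambda_L$, and $B_L$ the set of edges of $E_L$ that
meet $\partial\Lambda_L$, so that $|B_L|\le 4d^2L^{d-1}$. Following \cite{ANSW}, the
interface free energy of two Gibbs states $\Gamma$ and $\Gamma'$ for the couplings $J$ is
$$G_L=\log\Gamma\bigl(e^{\beta H_L}\bigr)-\log\Gamma'\bigl(e^{\beta H_L}\bigr).$$

By a \emph{metastate} \cite{AW} we mean a probability kernel $J\mapsto\kappa_J$, concentrated on
the Gibbs states for $J$, that is coupling covariant: for every finitely supported
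$\delta$ the measure $\kappa_{J+\delta}$ is the image of $\kappa_J$ under the map that
reweights a state by $\exp(\beta\sum_e\delta_e\sigma_e)$ and normalizes it. Translation
covariance will not be needed. We call a metastate \emph{standard} if, for
$\Gamma\sim\kappa_J$, the pair $(J,\Gamma)$ is a limit in distribution of pairs
$(J,\Gamma_n)$, where $\Gamma_n$ are Gibbs measures in boxes increasing to $\ZZ^d$, with
free, periodic, antiperiodic or nonrandom fixed boundary conditions.

Given $J$, draw $\Gamma$ and $\Gamma'$ independently from two metastates. Let $J^0$ be
$J$ with the couplings in $E_L$ replaced by zero, and let
$\Gamma_0=\Gamma(\,\cdot\;e^{\beta H_L})/\Gamma(e^{\beta H_L})$ and similarly $\Gamma_0'$ be
the states with these couplings removed.

\begin{corollary}
\label{CorMeta}
For any two metastates, in any dimension,
$$\var\bigl(G_L\mid J^0,\Gamma_0,\Gamma_0'\bigr)\le 4\beta^2|B_L|\quad\text{a.s.},
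\qquad
\var\E\bigl(G_L\mid (J_e)_{e\in E_L}\bigr)\le 4\beta^2|B_L|.$$
If both metastates are standard, then also $\var G_L\le 4\beta^2|B_L|$.
\end{corollary}

Thus fluctuations of volume order, as derived under the hypothesis of \cite{ANSW}, do
not occur between standard metastates in any dimension. The corollary concerns the
Gibbs states in a metastate. It makes no assertion about the pure states into which
these may decompose, and does not determine their number.

\subsection{Self-averaging of the surface free energy}
The surface free energy of a boundary condition is $(F^h-F^\fr)/L^{d-1}$. As noted in
\cite{CWZ}, concentration in all couplings shows that it is self-averaging for $d\ge3$,
but not for $d=2$. Inequality (\ref{EqTail}) covers both cases.

\begin{corollary}
\label{CorSurface}
Let $d\ge2$ and $0<\beta\le\infty$. For any sequence of boundary conditions $h_L$ as in
(\ref{EqF}), the differences $\Delta_L=F^\fr-F^{h_L}$ satisfy, almost surely,
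$$\Delta_L-\E\Delta_L=O\bigl(L^{(d-1)/2}\log L\bigr).$$
\end{corollary}

\subsection{Influence of the boundary on local energies}
In the setting of Section~\ref{SecMain} let $\varepsilon_e(h)=\E J_e\langle\sigma_e\rangle_h$. For
$\beta<\infty$ integration by parts gives
$\varepsilon_e(h)=\beta\bigl(1-\E\langle\sigma_e\rangle_h^2\bigr)$, so that this number also
determines the mean overlap of two replicas at the bond $e$.

\begin{corollary}
\label{CorLocal}
For $0<\beta\le\infty$ and any two boundary conditions,
$$\sum_{e\in I}\bigl(\varepsilon_e(h)-\varepsilon_e(h')\bigr)^2\le 8|B|.$$
\end{corollary}

\section{Boundary conditions}
\label{SecBC}
In this section $\Lambda=\Lambda_L$ with $L\ge3$, the interior bonds are the edges in
$E_L$, and the couplings are standard normal.

\subsection{Exterior spins and periodic conditions}
For the boundary conditions in (\ref{EqF}), the set $B$ consists of the $2dL^{d-1}$ edges
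that leave the box. Such an edge is attached to its endpoint in $\Lambda_L$, and $\xi_e$
is the spin at its other endpoint. Any finite spin system outside the box whose
interactions do not depend on $(J_e: e\in I\cup B)$ gives a boundary condition of this
form, after summing out the spins that are not adjacent to the box.

For periodic conditions, $B$ consists of the $dL^{d-1}$ edges that join opposite faces,
each attached to both its endpoints, and $\Xi_h=\{(1,\ldots,1)\}$. Antiperiodic
conditions have $\xi_e=-1$ on the edges between one or more pairs of faces.

\begin{proposition}
\label{PropSharp}
For $0<\beta\le\infty$ there is a constant $c>0$, depending only on $\beta$ and $d$, such
that for periodic and antiperiodic conditions, and for every $h$ as in (\ref{EqF}),
$$cL^{d-1}\le\var\bigl(F^h-F^\fr\bigr)\le 2dL^{d-1}.$$
The difference between the free energies under any two of these boundary conditions
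has variance at most $8dL^{d-1}$.
\end{proposition}

\subsection{Potentials on the surface}
A boundary condition may also act on the spins of the box directly, without passing
through random couplings. Let $k$ be a nonrandom function of the spins in
$\partial\Lambda_L$, with values in $(-\infty,\infty]$ and not identically infinite, and
let $F[k]$ be the free energy of $H_L+k$. Examples are uniform surface fields,
ferromagnetic surface interactions of any range, and hard constraints.

\begin{proposition}
\label{PropPotential}
For $0<\beta\le\infty$ and any two such functions,
$\var\bigl(F[k]-F[k']\bigr)\le 16d^2L^{d-1}$.
\end{proposition}

\section{Proof of Theorem~\ref{ThMain}}
\label{SecProof}
Let $n=|I|+|B|$, and let $\rho(dx)=e^{-V(x)}\,dx$ be the law of the couplings on $\RR^n$.
By (\ref{EqCouplings}) the Hessian $D^2V$ is bounded below by the identity, and $\rho$ has
moments of all orders. For a finite set $\cS$ and maps $u:\cS\to\RR^n$ and
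$a:\cS\to\RR$, define
\begin{align*}
f_{u,a}(x)&=\log\sum_{s\in\cS}e^{x\cdot u(s)+a(s)},\\
g_{u,a}(s\mid x)&=e^{x\cdot u(s)+a(s)-f_{u,a}(x)},\\
q_{u,a}(s)&=\int g_{u,a}(s\mid x)\,\rho(dx).
\end{align*}
The \emph{pair associated with} $(u,a)$ is the random element $(X,S)$ such that $X$ has
law $\rho$ and $S$ has conditional law $g_{u,a}(\cdot\mid X)$. Thus $S$ has law $q_{u,a}$,
which is strictly positive. For $b:\cS\to\RR$ set
$$R_b=b(S)-\E\bigl(b(S)\mid X\bigr).$$

The argument has three steps. We write the two free energies as functions $f_{u,a}$
with the same law $q_{u,a}$. We join these by a path along which the law stays fixed.
We then bound the variance of the derivative along the path, by conditioning on $S$.
The first two steps use Lemmas~\ref{LemGauge} and~\ref{LemPath}, and the third uses
Lemmas~\ref{LemCond} and~\ref{LemVar}.

\begin{lemma}
\label{LemGauge}
For $\beta<\infty$ the expected Gibbs probability of $(\sigma,\xi)$ under the boundary
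condition $h$ is $2^{-|\Lambda|}p_h(\xi)$.
\end{lemma}

\begin{lemma}
\label{LemPath}
Suppose that $q_{u_0,a_0}=q_{u_1,a_1}=q$, and set $u_t=(1-t)u_0+tu_1$. There is a
continuously differentiable path $(a_t:0\le t\le1)$ from $a_0$ to $a_1$ with
$q_{u_t,a_t}=q$ for every $t$.
\end{lemma}

\begin{lemma}
\label{LemCond}
For the pair associated with any $(u,a)$, and every $\theta\in\RR^n$, $b:\cS\to\RR$ and
$s\in\cS$,
$$\var\bigl(\theta\cdot X+R_b\mid S=s\bigr)\le|\theta|^2
+\E\Bigl(\var\bigl(b(S)\mid X\bigr)\Bigm| S=s\Bigr).$$
\end{lemma}

\begin{lemma}
\label{LemVar}
For the pair associated with any $(u,a)$, let $T=X\cdot v(S)+w(S)$, where
$v:\cS\to\RR^n$ and $w:\cS\to\RR$. If $\E TR_b=0$ for every $b$, then
$\var T\le\E|v(S)|^2$.
\end{lemma}

\subsection{Proof of Theorem~\ref{ThMain}}
We first show that $q_{u_0,a_0}=q_{u_1,a_1}=q$ implies that
\begin{equation}
\var_\rho\bigl(f_{u_1,a_1}-f_{u_0,a_0}\bigr)\le\sum_{s\in\cS}q(s)\,|u_1(s)-u_0(s)|^2.
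\label{EqStability}
\end{equation}
Take the path of Lemma~\ref{LemPath}, fix $t$, and let $(X,S)$ be associated with
$(u_t,a_t)$. For $v=u_1-u_0$ and $T=X\cdot v(S)+\dot a_t(S)$ we have
$$\partial_tf_{u_t,a_t}(X)=\E(T\mid X),\qquad
\partial_t\log g_{u_t,a_t}(S\mid X)=T-\E(T\mid X).$$
The sum $\sum_sb(s)q_{u_t,a_t}(s)$ does not depend on $t$. Differentiating it under the
integral sign gives, for every $b$,
$$0=\E\,b(S)\bigl(T-\E(T\mid X)\bigr)=\E TR_b.$$
By Lemma~\ref{LemVar} it follows that
$\var_\rho(\partial_tf_{u_t,a_t})\le\var T\le\sum_sq(s)|v(s)|^2$. Integration over $t$ and
Minkowski's inequality yield (\ref{EqStability}).

Now let $\beta<\infty$, so that $p_h$ and $p_{h'}$ are strictly positive on $\Xi_h$ and
$\Xi_{h'}$. Let $\pi$ be a coupling of these measures that attains $W_2$, and let $\cS$
be the set of triples $s=(\sigma,\xi,\xi')$ with $\pi(\xi,\xi')>0$. Define
\begin{align*}
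u_0(s)&=\beta\bigl((\sigma_e)_{e\in I},(\xi_e\sigma_e)_{e\in B}\bigr),&
a_0(s)&=-\beta h(\xi)+\log\frac{\pi(\xi,\xi')}{p_h(\xi)},\\
u_1(s)&=\beta\bigl((\sigma_e)_{e\in I},(\xi'_e\sigma_e)_{e\in B}\bigr),&
a_1(s)&=-\beta h'(\xi')+\log\frac{\pi(\xi,\xi')}{p_{h'}(\xi')}.
\end{align*}
Summation over $\xi'$ shows that $f_{u_0,a_0}(J)=-\beta F^h$. Hence $g_{u_0,a_0}(s\mid J)$ is
the Gibbs probability of $(\sigma,\xi)$ times $\pi(\xi,\xi')/p_h(\xi)$, and
Lemma~\ref{LemGauge} gives $q_{u_0,a_0}(s)=2^{-|\Lambda|}\pi(\xi,\xi')$. By symmetry
$f_{u_1,a_1}(J)=-\beta F^{h'}$, and $q_{u_1,a_1}$ is the same law. The interior
coordinates of $u_0$ and $u_1$ agree, so that $|u_1(s)-u_0(s)|=\beta|\xi-\xi'|$. Thus
(\ref{EqStability}) is the first inequality in (\ref{EqMain}). The second inequality and
the bound $\var\Delta\le|B|$ follow from $|\xi-\xi'|^2\le4|B|$ and $|\xi|^2\le|B|$.

To prove (\ref{EqTail}) we let $h$ compete with the free boundary condition. For
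$c\in\RR$ define a boundary condition $h_c$ on $\Xi_h\cup\{0\}$ by
$$e^{-\beta h_c(\xi)}=e^{-\beta h(\xi)}1_{\xi\in\Xi_h}+e^{\beta c}1_{\xi=0}.$$
Then $e^{-\beta F^{h_c}}=e^{-\beta F^h}+e^{\beta c}e^{-\beta F^\fr}$. With
$\ell(y)=\beta^{-1}\log(1+e^{\beta y})$ this reads
$$F^\fr-F^{h_c}=c+\ell(\Delta-c),\qquad F^h-F^{h_c}=\ell(c-\Delta).$$
Given the couplings, a sample of $\xi$ under $h_c$ is obtained by sampling $\xi$ under
$h$, keeping it with probability $\ell'(\Delta-c)$, and replacing it by $0$ with the
remaining probability $\ell'(c-\Delta)$. Consequently
$$W_2^2(p_{h_c},\delta_0)\le|B|\,\E\ell'(\Delta-c),\qquad
W_2^2(p_{h_c},p_h)\le|B|\,\E\ell'(c-\Delta).$$
In view of (\ref{EqMain}) the condition of Lemma~\ref{LemTail} (below) holds with $K=|B|$,
and this lemma gives (\ref{EqTail}).

Finally let $\beta\to\infty$. Every free energy converges to the corresponding minimum,
uniformly in the couplings. The Gibbs measures converge pointwise to the uniform laws
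on the minimizers, and hence $p_h$ and $p_{h'}$ converge. The variance bounds pass to the
limit, and so does (\ref{EqTail}), by Fatou's lemma.

\subsection{Proof of Lemma~\ref{LemGauge}}
For $\tau\in\{-1,1\}^\Lambda$ the couplings $(J_e\tau_e)$ have the same law as $(J_e)$,
because the $V_e$ are even. The Hamiltonian with couplings $(J_e\tau_e)$ at
$(\sigma,\xi)$ equals the Hamiltonian with couplings $(J_e)$ at $(\sigma\tau,\xi)$. Hence the
expected Gibbs probabilities of $(\sigma,\xi)$ and $(\sigma\tau,\xi)$ are equal. Their sum
over all $\tau$ is $p_h(\xi)$.

\subsection{Proof of Lemma~\ref{LemPath}}
The function
$$\Phi_t(a)=\int f_{u_t,a}\,d\rho-\sum_sq(s)a(s)$$
is smooth in $(t,a)\in\RR\times\RR^\cS$, because each derivative of the integrand is
bounded by a polynomial in $|x|$, locally uniformly in $(t,a)$. It is convex in $a$, and
does not change if a constant is added to $a$. Its gradient in $a$ is $q_{u_t,a}-q$, and
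its Hessian is the quadratic form $b\mapsto\E\var(b(S)\mid X)$. As $g_{u_t,a}>0$, this
form vanishes only at constant $b$. It is therefore positive definite on the hyperplane
$A=\{a:\sum_sq(s)a(s)=0\}$.

For $a\in A$ we have
$$\Phi_t(a)\ge\max_sa(s)-\max_s|u_t(s)|\int|x|\,\rho(dx),$$
which tends to infinity with $|a|$, since $q>0$. Thus $\Phi_t$ has a unique minimizer
$\tilde a_t$ on $A$, which is smooth in $t$ by the implicit function theorem. By
convexity and the invariance under constants, the solutions of $q_{u_t,a}=q$ are exactly
the functions $\tilde a_t+c$, for $c\in\RR$. In particular $a_0=\tilde a_0+c_0$ and
$a_1=\tilde a_1+c_1$, and we can take $a_t=\tilde a_t+(1-t)c_0+tc_1$.

\subsection{Proof of Lemma~\ref{LemCond}}
We use the Brascamp--Lieb inequality (\cite{BL}, Theorem~4.1). If a probability measure on
$\RR^n$ has a density proportional to $e^{-U}$, with $U\in C^2$ and $D^2U$ positive
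definite, then every square-integrable $\phi\in C^1$ satisfies
\begin{equation}
\var\phi\le\E\,\nabla\phi\cdot(D^2U)^{-1}\nabla\phi.
\label{EqBL}
\end{equation}
The law of $X$ given $S=s$ is of this form, with $U(x)=V(x)+f_{u,a}(x)-x\cdot u(s)$. The
Hessian of $f_{u,a}$ at $x$ is the covariance matrix of $u(S)$ given $X=x$. Hence, for
$z\in\RR^n$,
$$z\cdot D^2U(x)z\ge|z|^2+\var\bigl(z\cdot u(S)\mid X=x\bigr).$$
On the event $S=s$ we have $\theta\cdot X+R_b=b(s)+\phi(X)$, for
$\phi(x)=\theta\cdot x-\E(b(S)\mid X=x)$. By two applications of the Cauchy--Schwarz
inequality,
\begin{align*}
z\cdot\nabla\phi(x)&=z\cdot\theta-\cov\bigl(z\cdot u(S),b(S)\mid X=x\bigr)\\
&\le\Bigl(|\theta|^2+\var\bigl(b(S)\mid X=x\bigr)\Bigr)^{1/2}
\bigl(z\cdot D^2U(x)z\bigr)^{1/2}.
\end{align*}
The choice $z=(D^2U(x))^{-1}\nabla\phi(x)$ shows that the integrand on the right of
(\ref{EqBL}) is at most $|\theta|^2+\var(b(S)\mid X=x)$.

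\subsection{Proof of Lemma~\ref{LemVar}}
Because $\E R_b=0$, we may subtract a constant from $w$ and assume that $\E T=0$. Write
$$T=m(S)+T^\circ,\qquad m(S)=\E(T\mid S).$$

The operator $\mathcal L$ on $L_2(q_{u,a})$ given by $\mathcal Lb(s)=\E(R_b\mid S=s)$
satisfies
$$\E\,b'(S)\mathcal Lb(S)=\E\,b'(S)R_b=\E R_{b'}R_b.$$
It is therefore self-adjoint, and its kernel consists of the $b$ with $R_b=0$, which are
the constants. As the space is finite-dimensional, the range of $\mathcal L$ is the set
of all functions with mean zero. Choose $b$ with $\mathcal Lb=-m$, so that
$$R_b=-m(S)+R^\circ,\qquad\E(R^\circ\mid S)=0.$$
The hypothesis $\E TR_b=0$ becomes
\begin{equation}
\E T^\circ R^\circ=\E m(S)^2.
\label{EqOrth}
\end{equation}

Apply Lemma~\ref{LemCond} with this $b$ and $\theta=v(s)$. Given $S=s$, the centered version
of $v(s)\cdot X+R_b$ is $T^\circ+R^\circ$. Averaging over $s$, and using that
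$\E\var(b(S)\mid X)=\E R_b^2$, we find
$$\E(T^\circ+R^\circ)^2\le\E|v(S)|^2+\E R_b^2
=\E|v(S)|^2+\E m(S)^2+\E(R^\circ)^2.$$
By (\ref{EqOrth}) the left side equals $\E(T^\circ)^2+2\E m(S)^2+\E(R^\circ)^2$. The terms
$\E(R^\circ)^2$ cancel, and there remains
$$\var T=\E(T^\circ)^2+\E m(S)^2\le\E|v(S)|^2.$$

\subsection{An auxiliary lemma on tails}
The next lemma adapts the argument of Gromov and Milman \cite{GM}, by which a Poincar\'e
inequality implies exponential concentration.

\begin{lemma}
\label{LemTail}
Let $\ell(y)=\beta^{-1}\log(1+e^{\beta y})$, with $0<\beta<\infty$, and let $\Delta$ be a
square-integrable variable. Suppose that $\var\ell(Y-c)\le K\,\E\ell'(Y-c)$ for every
$c\in\RR$, both for $Y=\Delta$ and for $Y=-\Delta$. Then
$\E\exp\bigl(|\Delta-\E\Delta|/(20r)\bigr)\le2$, for $r=(K+7/\beta^2)^{1/2}$.
\end{lemma}

\begin{proof}
Let $\eta$ be independent of $\Delta$, with the logistic distribution function $\ell'$.
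It is symmetric with variance $\pi^2/(3\beta^2)$, and $\ell'(y)=\PP(y+\eta>0)$ and
$\ell(y)=\E(y+\eta)_+$. For $y\le0$,
$$\E(y+\eta)_+^2=\int_0^\infty2t\,\ell'(y-t)\,dt\le\frac{2e^{\beta y}}{\beta^2}
\le\frac{4\ell'(y)}{\beta^2}.$$
For $y>0$ we have $\var(y+\eta)_+\le\var\eta$ and $\ell'(y)\ge1/2$. In both cases
$\var(y+\eta)_+\le7\ell'(y)/\beta^2$. Decomposing the variance given $\Delta$, we see that
$Z=\Delta+\eta$ satisfies
$$\var(Z-c)_+\le r^2\,\PP(Z>c),\qquad c\in\RR.$$

Let $\mu$ be a median of $Z$. For $c\ge\mu$ the Cauchy--Schwarz inequality gives
$(\E(Z-c)_+)^2\le\frac12\E(Z-c)_+^2$, whence
$$4r^2\,\PP(Z>c+2r)\le\E(Z-c)_+^2\le2r^2\,\PP(Z>c).$$
By iteration $\PP(Z>\mu+t)\le2^{-t/(2r)}$ for $t\ge0$. The same argument applies to $-Z$.
Integrating the two tails we obtain
$$\E e^{|Z-\mu|/(20r)}\le1+\frac2{10\log2-1}<\sqrt2.$$
If $Z'$ is a copy of $Z$ that is independent of $(\Delta,\eta)$, then
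$\Delta-\E\Delta=\E(Z-Z'\mid\Delta)$. The lemma follows from Jensen's inequality and
$|Z-Z'|\le|Z-\mu|+|Z'-\mu|$.
\end{proof}

\section{Proofs for Section~\ref{SecApp}}
\label{SecProofApp}

\begin{proof}[Proof of Corollary~\ref{CorMeta}]
We treat the outer layer of the box as its exterior. Take the set of sites
$\Lambda^\circ=\Lambda_L\setminus\partial\Lambda_L$, the boundary bonds $B=B_L$ and the
interior bonds $I=E_L\setminus B_L$. Attach every edge to its endpoints in
$\Lambda^\circ$. For a configuration $\tau$ on $\partial\Lambda_L$ and $e\in B_L$, let
$\xi_e(\tau)$ be the product of $\tau$ over the endpoints of $e$ in $\partial\Lambda_L$.
For any nonzero measure $\nu$ on the configurations $\tau$, define a boundary condition by
$e^{-\beta h(\zeta)}=\nu\{\tau:\xi(\tau)=\zeta\}$, on the set where this is positive. Then
\begin{equation}
\sum_\tau\nu(\tau)\sum_{\sigma\in\{-1,1\}^{\Lambda^\circ}}e^{-\beta H_L(\sigma,\tau)}
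=e^{-\beta F^h}.
\label{EqPeel}
\end{equation}

All edges that meet $\Lambda^\circ$ belong to $E_L$. By the Gibbs property of $\Gamma$, the
spins in $\Lambda^\circ$ are therefore uniform under $\Gamma_0$ and independent of the other
spins. With $\nu$ the marginal of $\Gamma_0$ on $\partial\Lambda_L$, equation (\ref{EqPeel})
gives
$$\frac1{\Gamma(e^{\beta H_L})}=\Gamma_0\bigl(e^{-\beta H_L}\bigr)
=2^{-|\Lambda^\circ|}e^{-\beta F^h}.$$
Thus $G_L=\beta(F^h-F^{h'})$, where $h$ and $h'$ are determined by
$\omega=(J^0,\Gamma_0,\Gamma_0')$. By coupling covariance the law of $(\Gamma_0,\Gamma_0')$
given $J$ is $\kappa_{J^0}\times\kappa'_{J^0}$, for $\kappa$ and $\kappa'$ the two metastates.
Hence $\omega$ is independent of $(J_e)_{e\in E_L}$, and Theorem~\ref{ThMain}, applied given
$\omega$, proves the first assertion. By the same independence the conditional
expectation of $G_L$ given $(J_e)_{e\in E_L}$ is its integral over $\omega$, and the second
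assertion follows from the convexity of the variance. All moments exist, as
$|G_L|\le2\beta\sum_{e\in E_L}|J_e|$.

For the last assertion let $F^\fr$ refer to $\Lambda^\circ$, and set
$$D(J,\Gamma)=\log\Gamma\bigl(e^{\beta H_L}\bigr)-\beta F^\fr.$$
Let $\Gamma_n$ be one of the approximating measures, in a box that contains $\Lambda_L$ and
its neighbours. Let $Z_n(J)$ be its partition function, and let $J^B$ be $J$ with the
couplings in $B_L$ replaced by zero. Then
$$\Gamma_n\bigl(e^{\beta H_L}\bigr)=\frac{Z_n(J^0)}{Z_n(J)},\qquad
Z_n(J^B)=2^{-|\Lambda^\circ|}e^{-\beta F^\fr}Z_n(J^0),$$
so that $D(J,\Gamma_n)=\log Z_n(J^B)-\log Z_n(J)+|\Lambda^\circ|\log2$. The Hamiltonian of
$\Gamma_n$ is a sum of terms $\pm J_e\sigma_e$ with nonrandom signs, which can be absorbed in
the couplings. Apply Theorem~\ref{ThMain} to the large box, with $B=B_L$, all other bonds
interior, and $\Xi_h=\{(1,\ldots,1)\}$. This gives $\var D(J,\Gamma_n)\le\beta^2|B_L|$. The
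function $D$ is continuous, and the variance is lower semicontinuous under convergence
in distribution. Therefore $\sd D(J,\Gamma)\le\beta|B_L|^{1/2}$, and likewise for $\Gamma'$.
Finally, $G_L=D(J,\Gamma)-D(J,\Gamma')$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorSurface}]
Let $r_L^2=2dL^{d-1}+7/\beta^2$. By (\ref{EqTail}) and Markov's inequality, the event
$|\Delta_L-\E\Delta_L|>40r_L\log L$ has probability at most $2/L^2$. Apply the
Borel--Cantelli lemma.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorLocal}]
Let $Y$ be a smooth Lipschitz function of the couplings. Integration by parts gives
$\E Y(J_e^2-1)=\E J_e\partial_eY$. The variables $(J_e^2-1)/\sqrt2$ are centered and
orthonormal, and hence by Bessel's inequality
\begin{equation}
\sum_{e\in I\cup B}\bigl(\E J_e\partial_eY\bigr)^2\le2\var Y.
\label{EqBessel}
\end{equation}
For $\beta<\infty$ take $Y=F^{h'}-F^h$. Then
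$\partial_eY=\langle\sigma_e\rangle_h-\langle\sigma_e\rangle_{h'}$ for $e\in I$, and
(\ref{EqMain}) gives the result. The case $\beta=\infty$ follows by dominated convergence.
\end{proof}

\section{Appendix: proofs for Section~\ref{SecBC}}

\begin{proof}[Proof of Proposition~\ref{PropSharp}]
The upper bound follows from Theorem~\ref{ThMain}, since $|B|\le2dL^{d-1}$. For the last
assertion, compare both free energies with $F^\fr$ and use the triangle inequality for
the standard deviation.

For the lower bound we project on functions of single couplings, as in \cite{WA}. Let
$\beta<\infty$. Inequality (\ref{EqBessel}) with $Y=F^\fr-F^h$ gives
$$2\var\bigl(F^h-F^\fr\bigr)\ge\sum_{e\in B}\bigl(\E J_e\langle\xi_e\sigma_e\rangle_h\bigr)^2.$$
Fix $e\in B$ and a site $x$ to which it is attached. Let $M$ be the sum of the absolute
couplings of the other $2d-1$ bonds at $x$. With all other couplings fixed, let $\mu(t)$
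be the value of $\langle\xi_e\sigma_e\rangle_h$ at $J_e=t$. This function is nondecreasing,
its derivative being $\beta$ times a variance. Given $\xi$ and the spins other than
$\sigma_x$, the sign $\xi_e\sigma_e$ has Gibbs mean $\tanh\beta(t+y)$, for some $y$ with
$|y|\le M$. Hence $\mu(t)-\mu(-t)\ge2\tanh\beta(t-M)$ for $t>M$, while
$\mu(t)-\mu(-t)\ge0$ for every $t>0$. By the symmetry of $J_e$,
\begin{align*}
\E J_e\mu(J_e)&=\E J_e\bigl(\mu(J_e)-\mu(-J_e)\bigr)1_{J_e>0}\\
&\ge2\,\E J_e\tanh\bigl(\beta(J_e-M)\bigr)1_{J_e>M}=:2\gamma.
\end{align*}
The number $\gamma$ is positive and depends only on $\beta$ and $d$. Thus the variance is
at least $2\gamma^2|B|\ge2\gamma^2dL^{d-1}$. Since $\gamma$ increases with $\beta$, the bound
persists as $\beta\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropPotential}]
For $\beta<\infty$, equation (\ref{EqPeel}) with $\nu=e^{-\beta k}$ writes $F[k]$ as a free
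energy $F^h$ on $\Lambda^\circ$ with boundary bonds $B_L$, and similarly for $k'$. By
(\ref{EqMain}) the variance is at most $4|B_L|\le16d^2L^{d-1}$. The case $\beta=\infty$
follows from the uniform convergence of the free energies.
\end{proof}

\end{document}
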